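# Asymptotics of best polytopal approximation of arbitrary convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the first-order term of the error of best approximation of an arbitrary convex body in $\mathbb R^d$ by polytopes with $n$ vertices or $n$ facets, as $n\to\infty$. The error is measured by weighted volume, Hausdorff distance, or mean width, and the polytopes may be inscribed, circumscribed, or unrestricted. The formulas known for bodies with $C^2$ boundary turn out to require no regularity at all. For the first two errors we also determine the limiting distribution of the vertices or facets of near-optimal polytopes. The proofs treat approximation as a short-range interaction on the normal bundle of the body.

*Key words and phrases.* Polytopal approximation, affine surface area, short-range interactions, generalized curvature.

## 1. Introduction and main results

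The study of best approximation of a convex body $K\subset\mathbb R^d$ by polytopes goes back to Fejes Tóth [7] and, in the plane, to McClure and Vitale [16]. Suppose that $\partial K$ is of class $C^2$ with Gauss curvature $\kappa>0$. Gruber [12] proved that the best inscribed polytope $P_n$ with $n$ vertices satisfies
$$
\operatorname{vol}(K\setminus P_n)\sim \frac{\operatorname{del}_{d-1}}2\Big(\int_{\partial K}\kappa^{\frac1{d+1}}\Big)^{\frac{d+1}{d-1}}n^{-\frac2{d-1}},
$$
where $\operatorname{del}_{d-1}$ depends only on $d$. Similar formulas hold for circumscribed polytopes [12], unrestricted polytopes [15], Hausdorff distance [11, 18], and mean width [9]. Böröczky [3] removed the condition $\kappa>0$, keeping the $C^2$ assumption.

That assumption excludes intersections of balls, the $\ell^p$ balls with $1<p<2$, and every body with an edge. Yet the right-hand side makes sense for all convex bodies, since $\kappa$ exists almost everywhere. The analogous formulas for floating bodies [21] and random polytopes [20] are known in this generality, and Ludwig [14] settled best approximation in area for arbitrary planar bodies. To our knowledge, the problem for $d\ge3$ has remained open. We solve it here.

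The method comes from the work of Hardin, Saff, and Vlasiuk [13] on $k$-nearest neighbor Riesz energies. They show that asymptotics on cubes pass to rectifiable sets with no smoothness, provided the functional is monotone, short-range, and stable under removal of small sets. Approximation error is not stable with respect to surface area, because a null subset of $\partial K$ may carry all of its curvature. We recover stability on the outer parallel surface of $K$, which is also where Dudley [6] and Bronshtein and Ivanov [5] placed their nets. The local comparison with a paraboloid follows [12, 15].

The rest of this section states the results. Section 2 explains the strategy and develops the local geometry. Section 3 contains the main proofs. Section 4 identifies the constants and treats mean width.

### 1.1. Preliminaries

Throughout, $d\ge2$, $m=d-1$, and $K$ is a compact convex set with $r_0B^d\subset K\subset R_0B^d$, where $B^d$ is the unit ball and $r_0>0$. We write $\mathcal H_m$ for Hausdorff measure.

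A point of $\partial K$ is *normal* if $\partial K$ is locally the graph of a convex function with a second-order Taylor expansion at that point. We use the following forms of Alexandrov's theorem; see [19, §2.6] and [17].

- $\mathcal H_m$-almost every point of $\partial K$ is normal, and $\int_{\partial K}\kappa\,d\mathcal H_m<\infty$.
- At a normal point $x$, with outer unit normal $u$ and Weingarten map $\mathcal W$, every outer unit normal $u'$ at $x'\in\partial K$ satisfies
$$
u'-u=\mathcal W(x'-x)+o(|x'-x|).\tag{1.1}
$$

Let $Y$ be the set of normal points at which $\kappa>0$.

We fix a *type* $\sigma$ and a *position* $\iota$. The *elements* of a polytope $P$ are its vertices if $\sigma=-1$ and its facets if $\sigma=1$. Their number is $N(P)$. We call $P$ *admissible* if $P\subset K$ when $\iota=1$, and if $P\supset K$ when $\iota=-1$. There is no restriction when $\iota=0$.

Let $w:\mathbb R^d\to\mathbb R$ be continuous with $\inf w>0$, and let $H_K$ be the support function of $K$. Put
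$$
\Delta_w(P)=\int_{P\triangle K}w\,dx,\qquad \Delta_\infty(P)=\max_{|u|=1}|H_P(u)-H_K(u)|.
$$
The second quantity is the Hausdorff distance. Let $\mathcal E_w(K,n)$ and $\mathcal E_\infty(K,n)$ be the infima of these errors over admissible $P$ with $N(P)\le n$. Define finite measures on $\partial K$ by
$$
d\mu_w=w^{\frac{d-1}{d+1}}\kappa^{\frac1{d+1}}\,d\mathcal H_m,\qquad d\mu_\infty=\kappa^{1/2}\,d\mathcal H_m .
$$

A sequence of admissible $P_n$ with $N(P_n)\le n$ is *asymptotically optimal* if the ratio of its error to the infimum tends to $1$. Its *counting measures* place mass $1/n$ at one arbitrarily chosen point of each element.

### 1.2. Asymptotics of best approximation

**Theorem 1.1.** *There is a constant $c_1=c_1(d,\sigma,\iota)\in(0,\infty)$ such that for every convex body $K\subset\mathbb R^d$ and every weight $w$,*
$$
\lim_{n\to\infty}n^{\frac2{d-1}}\mathcal E_w(K,n)=c_1\,\mu_w(\partial K)^{\frac{d+1}{d-1}}.
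$$
*If $\mu_w(\partial K)>0$, the counting measures of every asymptotically optimal sequence converge weak-star to $\mu_w/\mu_w(\partial K)$.*

For $w\equiv1$, the number $\mu_w(\partial K)$ is the affine surface area of $K$. In the notation of [12, 15], $2c_1$ equals $\operatorname{del}_{m}$ for inscribed polytopes with $n$ vertices and $\operatorname{div}_{m}$ for circumscribed polytopes with $n$ facets. For unrestricted polytopes it equals $\operatorname{ldel}_{m}$ or $\operatorname{ldiv}_{m}$, respectively.

**Theorem 1.2.** *Let $\vartheta_m$ be the least density of a covering of $\mathbb R^m$ by unit balls, and $v_m$ the volume of one such ball. For every convex body $K\subset\mathbb R^d$,*
$$
\lim_{n\to\infty}n^{\frac2{d-1}}\mathcal E_\infty(K,n)=c\Big(\frac{\vartheta_m}{v_m}\int_{\partial K}\kappa^{1/2}\,d\mathcal H_m\Big)^{\frac2{d-1}},
$$
*where $c=1/2$ if $\iota=\pm1$ and $c=1/4$ if $\iota=0$. If the integral is positive, the counting measures of every asymptotically optimal sequence converge weak-star to $\mu_\infty/\mu_\infty(\partial K)$.*

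For smooth bodies, limiting distributions were studied in [3, 10]. In both theorems the singular part of the curvature contributes nothing. In particular, the error is $o(n^{-2/(d-1)})$ exactly when $\kappa=0$ almost everywhere.

### 1.3. Relation to approximation in mean width

Let $\mathcal E_{\rm mw}(K,n)$ be the infimum of $\int_{S^m}|H_P-H_K|\,d\mathcal H_m$ over admissible $P$ with $N(P)\le n$.

**Theorem 1.3.** *For every convex body $K\subset\mathbb R^d$,*
$$
\lim_{n\to\infty}n^{\frac2{d-1}}\mathcal E_{\rm mw}(K,n)=c_1(d,-\sigma,-\iota)\Big(\int_{\partial K}\kappa^{\frac d{d+1}}\,d\mathcal H_m\Big)^{\frac{d+1}{d-1}}.
$$

### 1.4. Notational conventions

We treat the *volume problem* and the *Hausdorff problem* together, writing $\mu$ for $\mu_w$ or $\mu_\infty$ accordingly. Balls $B(y,r)$ are closed, $Q_L=(-L/2,L/2)^m$, and $|E|$ is Lebesgue measure in $\mathbb R^m$.

Put $q(y)=|y|^2/2$. Every affine function on $\mathbb R^m$ has the form
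$$
a_{p,t}(y)=q(y)+t-\tfrac12|y-p|^2,
$$
and $p$ is its slope. Constants $C_d$ depend only on $d$, and constants $C_K$ only on $K$ and $w$. Constants $C$ may also depend on the set $G_0$ of Section 2.3, but not on $L$, $M$, $\tau$, or $h$.

## 2. Geometry of approximating polytopes

### 2.1. Proof strategy and the normal bundle

A *site* is a pair $(p,t)\in\mathbb R^m\times\mathbb R$. A finite set $S$ of sites defines a convex function $q+g_S$ as follows.

- For $\sigma=1$, it is the maximum of the functions $a_{p,t}$.
- For $\sigma=-1$, it is the lower convex envelope of the points $(p,q(p)+t)$.

We establish counterparts of the four properties in [13].

(i) *Monotonicity.* Directly from the definition, $\sigma g_S$ increases with $S$, and $\sigma g_S\le\max_S\sigma t$.

(ii) *Asymptotics on cubes.* The optimal cost of approximating $q$ on large cubes is nearly attained by sites of controlled height (Lemma 3.1).

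(iii) *Short-range property.* Where $g_S$ is bounded, it is determined by the nearby sites (Lemma 2.1).

(iv) *Stability.* The part of $\partial K$ away from a large compact subset of $Y$ needs few elements (Lemma 3.2).

For (iv), let $\Sigma=\partial(K+B^d)$, a compact $C^{1,1}$ hypersurface. For $z\in\Sigma$, let $x(z)$ be the nearest point of $K$ and put $u(z)=z-x(z)$. The pairs $(x(z),u(z))$ are exactly the *normal pairs*, each consisting of a boundary point of $K$ and an outer unit normal there. Both maps are $1$-Lipschitz. With $x=x(z)$, $x'=x(z')$, and likewise for $u$, set
$$
b(z,z')=\langle x-x',u-u'\rangle=\big(H_K(u)-\langle x',u\rangle\big)+\big(H_K(u')-\langle x,u'\rangle\big).\tag{2.1}
$$
Both brackets are nonnegative, and $b(z,z')\le|z-z'|^2/4$. Stability will be measured by the finite Borel measure
$$
\nu(E)=\mathcal H_m\{z\in\Sigma:x(z)\in E\cap Y\}.
$$

### 2.2. Main geometric lemma and the set of large errors

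**Lemma 2.1.** *Let $M>0$, and let $\varphi$ be convex with $|\varphi-q|\le M$ on $B(y,5\sqrt M)$.*

(a) *If $a_{p,t}$ supports $\varphi$ at $y$, then $|p-y|\le2\sqrt M$, $|t|\le M$, and $\{\varphi=a_{p,t}\}\subset B(y,4\sqrt M)$.*

(b) *The contact set of the supporting function of slope $y$ lies in $B(y,2\sqrt M)$.*

*Proof.* (a) The function $a_{p,t}-q$ is at most $M$ on the ball and at least $-M$ at $y$. If $|p-y|>2\sqrt M$, moving a distance $2\sqrt M$ from $y$ towards $p$ increases it by more than $2M$, which is impossible. Its values at $p$ and $y$ now give $|t|\le M$. A contact point $y'$ in the ball satisfies $t-|y'-p|^2/2\ge-M$, so $|y'-y|\le4\sqrt M$. The contact set is convex, so it has no points outside the ball.

(b) On the ball, $\varphi(y')-\langle y,y'\rangle$ differs by at most $M$ from $|y'-y|^2/2$ plus a constant. It therefore exceeds its value at $y$ when $2\sqrt M<|y'-y|\le5\sqrt M$. By convexity the same holds farther out. ∎

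**Lemma 2.2.** *Let $\ell$ be convex on $Q_L$, let $g=\ell-q$, and let $1\le M\le\sqrt L$. Put*
$$
W=\{y:\ B(y,5\sqrt M)\subset Q_L\text{ and }|g|\le M\text{ on }B(y,5\sqrt M)\}.
$$
*Then the $6\sqrt M$-neighborhood $V$ of $\overline Q_{L+2}\setminus W$ satisfies*
$$
|V|\le C_d\big(|\{|g|>M/4\}|+\sqrt M\,L^{m-1}\big).
$$

*Proof.* Suppose $|g(y)|>M$ and $B(y,\sqrt M)\subset Q_L$. We claim that $|g|>M/4$ on a fixed proportion of this ball.

If $g(y)>M$, a supporting function of $\ell$ at $y$ shows that $g>M/2$ on half of the ball. If $g(y)<-M$, use
$$
g\Big(\frac{y+y'}2\Big)\le\frac{g(y)+g(y')}2+\frac{|y-y'|^2}8 .
$$
For each $y'$ in the ball, either $g(y')>M/4$ or $g((y+y')/2)<-M/4$. This proves the claim.

Take a maximal $2\sqrt M$-separated set of such points $y$. By the claim it has at most $C_dM^{-m/2}|\{|g|>M/4\}|$ members. Every point of $V$ lies within $C_d\sqrt M$ of this set or of $\partial Q_L$. ∎

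### 2.3. Paraboloid charts

Given orthonormal coordinates $(\xi,\zeta)\in\mathbb R^m\times\mathbb R$, the *lower boundary function* of $K$ is $f(\xi)=\min\{\zeta:(\xi,\zeta)\in K\}$.

Call $G_0\subset Y$ *uniform* if it is a finite disjoint union of compact sets, each of which has the following properties in suitable coordinates.

- It lies on the graph of $f$, over the interior of the projection of $K$.
- The Hessian $D^2f$ is continuous on its projection.
- The second-order Taylor remainder of $f$ is $o(|\xi-\xi_0|^2)$, uniformly for $\xi_0$ in its projection.

By the theorems of Egorov and Lusin, every Borel subset of $Y$ contains uniform sets of nearly full $(\mu+\nu)$-measure.

A *chart* is an affine map $T_i(y,v)=(\xi_i+A_iy,\ \alpha_i(y)+\lambda_i^2v)$, written in one of these coordinate systems. Let $f_i$ be the lower boundary function of $T_i^{-1}K$. Each chart comes with an open set $U$ whose closure meets $\partial K$ only in the graph of $f$. A point *lies over* $E\subset\mathbb R^m$ in the chart if it belongs to $U\cap T_i(E\times\mathbb R)$.

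**Lemma 2.3.** *Let $G_0$ be uniform, $O\supset G_0$ open, $L\ge1$, and $0<\tau<1/10$. There are a compact $G\subset G_0$ with $(\mu+\nu)(G_0\setminus G)<\tau$ and, for all small $h>0$, a finite family of charts with the following properties.*

(a) *$|f_i-q|\le\tau$ on $Q_{4L}$. The number $\lambda_i$ and the singular values of $A_i$ lie in $[h/C,Ch]$. Over $Q_{4L}$, the slopes of $f$ are at most $C$.*

(b) *The charts form groups with disjoint open sets $U_j\subset O$, independent of $h$. Within a group, the $y$-coordinates of different charts differ by nonzero vectors of $L\mathbb Z^m$. Every point of $\partial K$ within distance $h$ of $G$ lies over $\overline Q_L$ in some chart.*

(c) *The number $I_h$ of charts satisfies $|h^mL^mI_h-\mu(G)|\le\tau$.*

(d) *In the volume problem, $w\,|\det T_i|\,h^{-m-2}\in[1-\tau,1+\tau]$ on $U_j$. In the Hausdorff problem, any outer unit normals $u,u'$ of $K$ over $Q_{4L}$ satisfy $\langle u,u'\rangle\ge1-\tau$ and $\lambda_i^2|u_\zeta|h^{-2}\in[1-\tau,1+\tau]$.*

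*Proof.* After discarding a set of small measure, split $G_0$ into disjoint compact pieces $G_j$ on which $w$, $\nabla f$, and $D^2f$ have oscillation as small as we please. Let $w_j$, $\omega_j$, and $J_j$ be the values of $w$, $\sqrt{1+|\nabla f|^2}$, and $D^2f$ at one point of $G_j$. Let $U_j$ be a small neighborhood of $G_j$. For the charts of group $j$ put
$$
A_i=\lambda_iJ_j^{-1/2},\qquad 
\lambda_i=\begin{cases}h\big(\sqrt{\det J_j}/w_j\big)^{1/(m+2)}&\text{(volume)},\\ h\sqrt{\omega_j}&\text{(Hausdorff)}.\end{cases}
$$
Tile $\mathbb R^m$ by lattice translates $\xi_i+A_i\overline Q_L$. Keep the tiles within distance $h$ of the projection $G_j'$ of $G_j$. This gives (b).

For each kept tile, expand $f$ at a nearest point of $G_j'$ and replace the Hessian there by $J_j$. In the variable $y$, the resulting polynomial is $\alpha_i+\lambda_i^2q$ with $\alpha_i$ affine. This defines $\alpha_i$. Part (a) follows once the oscillations are small in terms of $\tau/L^2$ and $h$ is small.

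Since $G_j'$ is compact, the total area of the kept tiles tends to $|G_j'|$. Each tile has area $L^m\lambda_i^m(\det J_j)^{-1/2}$. With $\omega=\sqrt{1+|\nabla f|^2}$, we have
$$
d\mu_w=w^{\frac m{m+2}}(\det D^2f)^{\frac1{m+2}}d\xi,\qquad d\mu_\infty=\omega^{-m/2}(\det D^2f)^{1/2}d\xi .
$$
This yields (c). Part (d) follows from $|\det T_i|=\lambda_i^{m+2}(\det J_j)^{-1/2}$ and upper semicontinuity of the subdifferential of $f$. ∎

Suppose a point lies over $Q_{3L}$ at distance $O(h^2)$ from $\partial K$. This distance is between the values $\lambda_i^2|v-f_i(y)|\,|u_\zeta|$ for two normals $u$: one at the boundary point on the same vertical line, and one at a nearest boundary point. Hence, in the Hausdorff problem,
$$
(1-\tau)h^2|v-f_i(y)|\le\operatorname{dist}(T_i(y,v),\partial K)\le(1+\tau)h^2|v-f_i(y)|.\tag{2.2}
$$

## 3. Proofs of the main results

### 3.1. Asymptotics on cubes

Let $\ell$ be a maximum of finitely many affine functions. If $\sigma=-1$, let $N_L(\ell)$ count the vertices of its graph over $Q_L$. If $\sigma=1$, let it count the facets of the graph that lie entirely over $Q_L$. Taking infima over $\ell$ with $\iota(\ell-q)\ge0$ on $Q_L$, define
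$$
e_1(L)=\inf\Big\{N_L(\ell)+\int_{Q_L}|\ell-q|\Big\},\qquad e_\infty(L)=\inf\{N_L(\ell):|\ell-q|\le1\text{ on }Q_L\}.
$$
Put $\gamma_1=\liminf_{L\to\infty}e_1(L)/L^m$, and define $\gamma_\infty$ likewise. We write $\gamma$ for whichever is relevant.

The choice of the level $M$ in the next proof is a device from Lipschitz truncation; compare [8].

**Lemma 3.1.** *We have $0<\gamma<\infty$. For every $\eta>0$ there are arbitrarily large $L$, a number $M\in[1,\sqrt L]$, and a finite set $S$ of sites such that:*

(a) *Every site has $p\in\overline Q_{L+4}$ and $|t|\le M$. If $\iota=-\sigma$, it also has $\iota t\ge0$.*

(b) *$|g_S|\le M$ and $\iota g_S\ge0$ on $\overline Q_{L+2}$.*

(c) *In the volume problem, $\#S+\int_{Q_L}|g_S|\le(\gamma+\eta)L^m$. In the Hausdorff problem, $M=1$ and $\#S\le(\gamma+\eta)L^m$.*

*Proof.* Put $t_0=\sigma/2$ if $\iota=\sigma$, and $t_0=0$ otherwise. The cubes of the lattice $m^{-1/2}\mathbb Z^m$ have diameter $1$. If a set $S$ contains the sites $(p,t_0)$ at all corners $p$ of such a cube, then on that cube
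$$
\sigma g_S\ge\sigma t_0-\tfrac12.\tag{3.1}
$$
Using these sites throughout $\overline Q_{L+4}$ shows that $\gamma<\infty$.

For positivity, apply Lemma 2.2 with $M=1$. If $|\ell-q|\le1$, the set $W$ contains $Q_{L-10}$. If $\int_{Q_L}|\ell-q|$ is a sufficiently small multiple of $L^m$, then $|W|\ge L^m/2$ for large $L$. By Lemma 2.1, every facet over a point of $W$ lies over a ball of radius $4$ about that point. In both cases $N_L(\ell)\ge L^m/C_d$. Thus $\gamma>0$.

Now choose a large $L$ and a competitor $\ell$ of cost at most $(\gamma+\eta/2)L^m$. Write $g=\ell-q$ on $Q_L$. In the Hausdorff problem take $M=1$; then $V$ lies in a boundary layer of bounded width. In the volume problem, the identity $\int_0^\infty|\{|g|>M/4\}|\,dM=4\int|g|$ provides $M\in[1,\sqrt L]$ with
$$
M\,|\{|g|>M/4\}|\le\frac8{\log L}\int_{Q_L}|g|.
$$
In both problems, therefore, the set $V$ of Lemma 2.2 satisfies $M|V|=o(L^m)$.

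Consider the facets of $\ell$ whose projections meet $W$. Let $S_0$ consist of their sites if $\sigma=1$, and of the sites of their vertices if $\sigma=-1$. By Lemma 2.1 these sites satisfy (a), $\#S_0\le N_L(\ell)$, and $g_{S_0}=g$ on $W$.

Let $S_1$ consist of the sites $(p,t_0)$ at the corners of all lattice cubes meeting $\overline Q_{L+2}\setminus W$. Then $\#S_1\le C_d|V|$. The set $S=S_0\cup S_1$ satisfies (a).

By monotonicity, $\sigma g_S\le M$, and $\sigma g_S\le0$ when $\iota=-\sigma$. Also $\sigma g_S\ge\sigma g$ on $W$, while (3.1) holds on $\overline Q_{L+2}\setminus W$. This proves (b).

Finally, let $y\in Q_L\setminus V$. Lemma 2.1, applied to $q+g_S$, shows that $g_S(y)$ is determined by sites within $4\sqrt M$ of $y$. None of them is in $S_1$, so $g_S(y)=g(y)$. Hence $\int_{Q_L}|g_S|\le\int_{Q_L}|g|+M|V|$, and (c) follows. ∎

### 3.2. Stability

**Lemma 3.2.** *Let $G\subset Y$ be compact. As $\varepsilon\to0$, the set*
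$$
\{z\in\Sigma:\operatorname{dist}(x(z),G)\ge\sqrt\varepsilon\}
$$
*can be covered by at most $\big(C_K\,\nu(Y\setminus G)+o(1)\big)\varepsilon^{-m/2}$ sets, on each of which $b(z,z')\le\varepsilon$.*

*Proof.* By Rademacher's theorem, the maps $x$ and $u$ are differentiable almost everywhere on $\Sigma$. Let $\Sigma_0$ be the set of points of differentiability at which $Dx$ or $Du$ has a nontrivial kernel in the tangent space.

Almost every $z$ with $x(z)\notin Y$ belongs to $\Sigma_0$. Indeed, the non-normal points form a null set, so by the area formula the Jacobian of $x$ vanishes almost everywhere on their preimage. If instead $x(z)$ is normal with $\kappa=0$, then (1.1) gives $Du=\mathcal W\,Dx$, which has rank less than $m$.

Fix $\theta>0$. By Egorov's theorem there is a compact $F\subset\Sigma_0$ with $\mathcal H_m(\Sigma_0\setminus F)<\theta$, at whose points $x$ and $u$ are uniformly differentiable. For $z\in F$, consider the quadratic form
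$$
\phi_z(v)=\langle Dx\,v,Du\,v\rangle
$$
on the tangent space. By (2.1), $0\le\phi_z(v)\le|v|^2/4$. The form vanishes at some unit vector $v_z$. Since it is nonnegative, $v_z$ lies in its kernel, and
$$
\phi_z(v)\le\tfrac14|v-\langle v,v_z\rangle v_z|^2 .
$$
Let $\pi_z$ be the orthogonal projection onto the tangent space. Uniformly for $z\in F$ and $z',z''\in\Sigma\cap B(z,2r)$,
$$
b(z',z'')=\phi_z(\pi_z(z'-z''))+o(r^2).
$$

Take $r=R\sqrt\varepsilon$ with $R\ge1$ fixed. Split $\Sigma\cap B(z,2r)$ into $C_dR^{m-1}$ sets whose projections lie in tubes parallel to $v_z$, with cross-sections of diameter $\sqrt\varepsilon$. For small $\varepsilon$ we have $b\le\varepsilon$ on each of them. The $\sqrt\varepsilon$-neighborhood of $F$ is covered by $C_Kr^{-m}$ balls $B(z,2r)$ with $z\in F$. It therefore requires only $C_KR^{-1}\varepsilon^{-m/2}$ sets.

Among the points still to be covered, choose a maximal $\sqrt\varepsilon$-separated subset. The open balls of radius $\sqrt\varepsilon/2$ about its members are disjoint. They avoid $F$, and they avoid $x^{-1}(G)$ because $x$ is $1$-Lipschitz. Their intersections with $\Sigma$ thus have total measure at most $\nu(Y\setminus G)+\theta$. So there are at most $C_K(\nu(Y\setminus G)+\theta)\varepsilon^{-m/2}$ of them. The concentric balls of radius $\sqrt\varepsilon$ cover the remaining points, and $b\le\varepsilon$ on each.

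Since $\theta$ and $1/R$ are arbitrary, the lemma follows. ∎

### 3.3. A local lower bound

For an open set $O$, let $N(P;O)$ count the elements of $P$ contained in $O$. Put $\Delta_w(P;O)=\int_{O\cap(P\triangle K)}w$.

**Proposition 3.3.** *Let $h\to0$ along a sequence, and let admissible polytopes $P_h$ converge to $K$ in the Hausdorff metric. Then*
$$
\liminf\big(h^mN(P_h;O)+h^{-2}\Delta_w(P_h;O)\big)\ge\gamma_1\mu_w(O).\tag{3.2}
$$
*If $\Delta_\infty(P_h)\le h^2$, then also*
$$
\liminf h^mN(P_h;O)\ge\gamma_\infty\mu_\infty(O).\tag{3.3}
$$

*Proof.* Take a uniform $G_0\subset Y\cap O$ and apply Lemma 2.3. Let $\ell_i$ be the lower boundary function of $T_i^{-1}P_h$. For small $h$, its graph over $Q_L$ is mapped into the corresponding $U_j$. Different charts therefore count different elements and disjoint parts of $P_h\triangle K$.

Admissibility and Lemma 2.3(a) give $\iota(\ell_i+\iota\tau-q)\ge0$ on $Q_L$. So $\ell_i+\iota\tau$ is a competitor for $e_1(L)$. Each chart contributes at least
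$$
(1-\tau)\,h^m\big(e_1(L)-2\tau L^m\big)
$$
to the expression in (3.2).

If $\Delta_\infty(P_h)\le h^2$, every point of $\partial P_h$ is within $h^2$ of $\partial K$. By (2.2), $|\ell_i+\iota\tau-q|\le s^2:=1+4\tau$ on $Q_L$. The function $y\mapsto s^{-2}(\ell_i(sy)+\iota\tau)$ shows that $N_L(\ell_i)\ge e_\infty(L/s)$.

In both cases, sum over the charts using Lemma 2.3(c). Then take $L$ large and $\tau$ small, and exhaust $Y\cap O$ by sets $G_0$. ∎

### 3.4. Construction of near-optimal polytopes

**Proposition 3.4.** *There are admissible polytopes $P_h$, defined for all small $h>0$, with*
$$
\limsup_{h\to0}\big(h^mN(P_h)+h^{-2}\Delta_w(P_h)\big)\le\gamma_1\mu_w(\partial K).
$$
*There are also admissible polytopes $P_h$ with $\Delta_\infty(P_h)\le h^2$ and*
$$
\limsup_{h\to0}h^mN(P_h)\le\gamma_\infty\mu_\infty(\partial K).
$$

*Proof.* We choose the parameters in the following order.

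1. Fix a small $\eta>0$ and put $\tau=\eta^{1+m/2}$.
2. Choose a uniform $G_0$ with $\nu(Y\setminus G_0)<\tau$.
3. Take $L,M,S$ from Lemma 3.1, with $L$ large in terms of $G_0$ and $\eta$.
4. Take $G$ and the charts from Lemma 2.3, and let $h$ be small.

Put $\varepsilon=\eta h^2$ and $\beta_0=1+2\varepsilon/r_0$. Let $\beta=\beta_0$ if $\iota=\sigma$, and $\beta=1$ otherwise.

**Step 1: the polytope.** Call $x\in\partial K$ *good* if it lies over $\overline Q_L$ in some chart, and *bad* otherwise. Bad points are at distance at least $h$ from $G$. By Lemma 3.2 and (2.1), there is a set $Z$ of normal pairs at bad points, with
$$
h^m\#Z\le C_K\eta,\tag{3.4}
$$
having the following property. For each normal pair $(x,u)$ with $x$ bad, some $(x',u')\in Z$ satisfies
$$
\beta_0\langle x',u\rangle\ge H_K(u),\qquad \beta_0\langle x,u'\rangle\ge H_K(u').\tag{3.5}
$$
Here we used $\beta_0(H_K-\varepsilon)\ge H_K$ on the unit sphere.

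If $\sigma=-1$, let $P$ be the convex hull of

- the *model points* $T_i(p,q(p)+t+\iota\tau)$, for all charts $i$ and all $(p,t)\in S$;
- the *background points* $\beta x'$, for $(x',u')\in Z$.

If $\sigma=1$, let $P$ be the intersection of

- the *model half-spaces* $T_i\{v\ge a_{p,t}(y)+\iota\tau\}$, for all charts $i$ and all $(p,t)\in S$;
- the *background half-spaces* $\{\langle\cdot,u'\rangle\le\beta^{-1}H_K(u')\}$, for $(x',u')\in Z$.

In both cases $N(P)\le I_h\#S+\#Z$. The function $\ell_S=q+g_S+\iota\tau$ satisfies, in every chart,
$$
|\ell_S-f_i|\le M+2\tau,\qquad \iota(\ell_S-f_i)\ge0\qquad\text{on }\overline Q_{L+2}.\tag{3.6}
$$

**Step 2: admissibility and a crude bound.** We show that $P$ is admissible and that
$$
(1-CMh^2)K\subset P\subset(1+CMh^2)K.\tag{3.7}
$$

Let $\sigma=-1$. All generating points are within $CMh^2$ of $K$, and they lie in $K$ if $\iota=1$. Consider a normal pair $(x,u)$. If $x$ is bad, (3.5) gives $H_P(u)\ge\beta\beta_0^{-1}H_K(u)$. If $x=T_i(y,f_i(y))$ is good, then $P$ contains $T_i(y,\ell_S(y))$, so
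$$
H_P(u)\ge H_K(u)-\lambda_i^2|u_\zeta|\,(\ell_S(y)-f_i(y)).\tag{3.8}
$$
These bounds prove (3.7). They also give $H_P\ge H_K$ when $\iota=-1$.

Let $\sigma=1$. For a model half-space, the function $\psi=a_{p,t}+\iota\tau-f_i$ is concave on the whole domain of $f_i$. On $Q_{4L}$ it is within $\tau$ of $t+\iota\tau-|y-p|^2/2$. Hence $\psi<0$ outside $B(p,3\sqrt M)$. The part of $K$ cut off by the half-space thus lies over this ball, at most $M+2\tau$ above the graph of $f_i$. Nothing is cut off if $\iota=-1$. Every background half-space contains $\beta^{-1}K$. This proves the first inclusion in (3.7), and $P\supset K$ when $\iota=-1$.

If $x\in\partial K$ is bad, (3.5) gives $\beta_0\beta^{-1}x\notin\operatorname{int}P$. If $x$ is good and $r=CMh^2$, the point $(1+r)x$ lies over $Q_{L+2}$ and is at distance at least $rr_0$ from $K$. By (3.6) it lies outside $P$ when $C$ is large. This proves the second inclusion. When $\iota=1$, (3.5) and (3.6) show that no point of $\partial K$ is interior to $P$, so $P\subset K$.

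**Step 3: the Hausdorff problem.** Here $M=1$. We claim that $\Delta_\infty(P)\le(1+6\tau)h^2$. Put $r=(1+\tau)(1+2\tau)h^2$. Since $\eta$ is small, we may assume $(\beta_0-1)R_0\le h^2$.

If $\sigma=-1$, all generating points are within $r$ of $K$, by (2.2). Also $H_P\ge H_K-r$, by (3.5), (3.8), and Lemma 2.3(d). The claim follows.

Let $\sigma=1$. Take $z\in\partial P\setminus K$, with radial projection $x\in\partial K$. If $x$ is bad, then $z\in\beta_0K$. If $x$ is good, then $z$ lies over $Q_{L+2}$, at most $1+2\tau$ below the graph of $f_i$. In both cases $\operatorname{dist}(z,K)\le r$.

Conversely, take $x\in\partial K$. If no model half-space cuts it off, then $\beta^{-1}x\in P$. Otherwise $x$ lies over $Q_{2L}$ in some chart. By Step 2 and (2.2), $P$ contains every point of $K$ at distance at least $r$ from $\partial K$. Let $u$ be an outer unit normal at $x$. Nearby normals $u'$ satisfy $\langle u,u'\rangle\ge1-\tau$, so $x-(1-\tau)^{-1}ru$ is such a point. This proves the claim.

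By Lemmas 2.3(c) and 3.1(c) and by (3.4),
$$
h^mN(P)\le(\gamma_\infty+\eta)(\mu_\infty(\partial K)+\tau)+C_K\eta .
$$
Replacing $h$ by $h/\sqrt{1+6\tau}$ and letting $\eta\to0$ slowly proves the second assertion of the proposition.

**Step 4: the volume problem.** Let $\ell_i$ be the lower boundary function of $T_i^{-1}P$. By (3.7) and Lemma 2.3(a), $|\ell_i-q|\le M':=CM$ on $Q_{3L}$, where $M'\ge1$. Put $\rho=20\sqrt{M'}$, so that $\rho\le CL^{1/4}$. We apply Lemma 2.1 to $\ell_i$ with bound $M'$, and to $f_i$ with bound $\tau$.

*First claim: $\ell_i=\ell_S$ on $Q_{L-\rho}$.* Let $F$ be a facet of $P$ over a point $y$ of this cube.

If $\sigma=-1$, then $F$ lies over $Q_{L-12}$. The only generating points over that cube are the model points of chart $i$. So the vertices of $F$ are among these.

If $\sigma=1$, the slope $p$ of $F$ is within $2\sqrt{M'}$ of $y$. The face of $K$ with the same outer normal lies over $B(p,1)\subset Q_{L-12}$. For a background half-space, the corresponding face of $K$ contains a bad point. For a model half-space of another chart, it lies over $\overline Q_{L+6}$ in that chart. So $F$ comes from a model half-space of chart $i$.

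In either case, monotonicity gives $\ell_i(y)=\ell_S(y)$.

*Second claim: if $z\in\partial P$ lies over $Q_{L+2\rho}$ in no chart, then $z\in\beta_0K\setminus\operatorname{int}(\beta_0^{-1}K)$.* Let $F\ni z$ be a facet with outer normal $u$. By Lemma 2.1(a), $F$ has no point over $Q_{L+\rho}$ in any chart. By Lemma 2.1(b), $u$ therefore does not correspond to a slope in $\overline Q_{L+4}$ in any chart. It follows that $u$ is not the normal of a model half-space. By Lemma 2.1(a) for $f_i$, it is not a normal of $K$ at a good point either.

If $\sigma=-1$, the vertices of $F$ are background points, so $z\in\beta_0K$. Since $u$ is a normal at a bad point, (3.5) gives $\langle z,u\rangle=H_P(u)\ge\beta_0^{-1}H_K(u)$.

If $\sigma=1$, then $F$ comes from a background half-space, so $\langle z,u\rangle\ge\beta_0^{-1}H_K(u)$. By (3.7), the radial projection of $z$ onto $\partial K$ is within $CMh^2$ of $z$ and hence is bad. So $z\in\beta_0K$ by Step 2. This proves the second claim.

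The set $P\triangle K$ is covered by the radial segments joining $\partial P$ to $\partial K$. Each segment either lies in the shell of the second claim or lies over $Q_{L+2\rho+1}$ in some chart. The shell has weighted volume at most $C_K\eta h^2$. By the first claim,
$$
\int_{Q_{L+2\rho+1}}|\ell_i-f_i|\le\int_{Q_L}|g_S|+2\tau L^m+CM'\rho L^{m-1},
$$
and $M'\rho\le CL^{3/4}$. Combining this with (3.4) and Lemmas 2.3(c), 2.3(d), and 3.1(c), we obtain
$$
h^mN(P)+h^{-2}\Delta_w(P)\le(1+\tau)\big(\gamma_1+\eta+2\tau+CL^{-1/4}\big)\big(\mu_w(\partial K)+\tau\big)+C_K\eta .
$$
As $L$ was chosen after $G_0$, we may assume $CL^{-1/4}\le\eta$. Letting $\eta\to0$ slowly completes the proof. ∎

### 3.5. Fixing the number of elements, and the limiting distribution

*Proof of Theorem 1.1.* Put $\Gamma=\gamma_1\mu_w(\partial K)$. For convex bodies, convergence to $K$ in volume implies Hausdorff convergence [22]. Hence Proposition 3.3 applies to all the sequences below.

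Apply (3.2) to polytopes nearly attaining $\mathcal E_w(K,n)$, with $h=sn^{-1/m}$ and $O=\mathbb R^d$. This gives
$$
\liminf_{n\to\infty}n^{2/m}\mathcal E_w(K,n)\ge\sup_{s>0}\,(s^2\Gamma-s^{m+2})=\frac m{m+2}\Big(\frac2{m+2}\Big)^{2/m}\Gamma^{1+2/m}.\tag{3.9}
$$

For the upper bound, take $P_h$ from Proposition 3.4. Let $(\mathsf N,\mathsf D)$ be a cluster point of $(h^mN(P_h),h^{-2}\Delta_w(P_h))$. Then $\mathsf N+\mathsf D\le\Gamma$. Applying (3.2) with $sh$ in place of $h$ gives
$$
s^m\mathsf N+s^{-2}\mathsf D\ge\Gamma\qquad(s>0).
$$
The left side is thus minimized at $s=1$, which forces
$$
\mathsf N=\frac{2\Gamma}{m+2},\qquad \mathsf D=\frac{m\Gamma}{m+2}.\tag{3.10}
$$
So the pair converges to these values. Given $\theta>0$, choose $h$ with $nh^m=\mathsf N+\theta$. Then $N(P_h)\le n$ for large $n$, and
$$
\limsup_{n\to\infty}n^{2/m}\mathcal E_w(K,n)\le(\mathsf N+\theta)^{2/m}\mathsf D .
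$$
As $\theta\to0$ this matches (3.9). The asymptotic formula follows, with
$$
c_1=\frac m{m+2}\Big(\frac2{m+2}\Big)^{2/m}\gamma_1^{1+2/m}.
$$

Now let $\Gamma>0$ and let $P_n$ be asymptotically optimal. Define $h$ by $nh^m=\mathsf N$, so that
$$
\limsup\big(h^mN(P_n)+h^{-2}\Delta_w(P_n)\big)\le\Gamma .
$$
Let $O$ be open with $\mu_w(\partial O)=0$. The bounds (3.2) for $O$ and $\mathbb R^d\setminus\overline O$ add up to $\Gamma$, so both are asymptotically equalities. The argument for (3.10), applied in $O$, gives
$$
\frac{N(P_n;O)}n\to\frac{\mu_w(O)}{\mu_w(\partial K)} .
$$
The counting measures have mass at most $1$, and every open set is an increasing union of such sets $O$. The portmanteau theorem gives weak-star convergence. ∎

*Proof of Theorem 1.2.* Let $n(\delta)$ be the least value of $N(P)$ over admissible $P$ with $\Delta_\infty(P)\le\delta$. Propositions 3.3 and 3.4 give $\delta^{m/2}n(\delta)\to\gamma_\infty\mu_\infty(\partial K)$ as $\delta\to0$. Inverting this relation,
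$$
n^{2/m}\mathcal E_\infty(K,n)\to\big(\gamma_\infty\mu_\infty(\partial K)\big)^{2/m}.\tag{3.11}
$$
The constant is evaluated in Section 4.1.

Suppose $\mu_\infty(\partial K)>0$ and $P_n$ is asymptotically optimal. Apply (3.3) with $h^2=\Delta_\infty(P_n)$. Together with (3.11), it gives $\liminf N(P_n;O)/n\ge\mu_\infty(O)/\mu_\infty(\partial K)$ for every open $O$. Weak-star convergence follows as before. ∎

## 4. Connections to other approximation problems

### 4.1. The constants: tilings and coverings

The constants $c_1$ and $\gamma_\infty$ do not depend on $K$, so they can be read off from the ball. Comparison with [12, 15] gives the four values of $c_1$ listed after Theorem 1.1. We do not evaluate them further. Indeed, $\operatorname{div}_m$ is the constant of optimal quadratic quantization, which is the subject of Gersho's conjecture and is unknown for $m\ge3$; see [1].

For the ball, and for $\iota=-\sigma$, the results of [11, 18] state that
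$$
n^{2/m}\mathcal E_\infty(B^d,n)\to\frac12\Big(\frac{\vartheta_m}{v_m}\,\mathcal H_m(S^m)\Big)^{2/m}.
$$
Hence $\gamma_\infty^{2/m}=\frac12(\vartheta_m/v_m)^{2/m}$ in these two cases.

Adding a constant to $\ell$ shows that $e_\infty(L)$ is the same for $\iota=1$ and $\iota=-1$. The substitution $\ell\mapsto\frac12(\ell(\sqrt2\,\cdot)+1)$ shows that $e_\infty(L)$ for $\iota=0$ equals $e_\infty(L/\sqrt2)$ for $\iota=1$. Thus $\gamma_\infty^{2/m}$ is halved in the unrestricted case. This gives the constants in Theorem 1.2.

### 4.2. Polarity and mean width

We use the following identity, valid for every convex body with the origin in its interior. It is a special case of the integral transformation in [4, §6], which builds on [2]:
$$
\int_{\partial K^\circ}|x|^{1-d}\,\kappa_{K^\circ}^{\frac1{d+1}}\,d\mathcal H_m=\int_{\partial K}\kappa_K^{\frac d{d+1}}\,d\mathcal H_m.\tag{4.1}
$$

*Proof of Theorem 1.3.* Choose a weight $w$ equal to $|x|^{-d-1}$ near $\partial K^\circ$. The radial function of $P^\circ$ is $1/H_P$. For $P$ close to $K$, integration in polar coordinates therefore gives
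$$
\int_{S^m}|H_P-H_K|\,d\mathcal H_m=\int_{P^\circ\triangle K^\circ}w\,dx .
$$
Polarity exchanges vertices with facets and reverses inclusions, so it replaces $(\sigma,\iota)$ by $(-\sigma,-\iota)$.

In both minimization problems, polytopes with error tending to zero converge to the given body in the Hausdorff metric. Consequently, for large $n$, $\mathcal E_{\rm mw}(K,n)$ equals $\mathcal E_w(K^\circ,n)$ for the class $(-\sigma,-\iota)$. Theorem 1.1 and (4.1) complete the proof. ∎

## References

[1] A. D. Aydin and M. Iacobelli, Local crystallization in three-dimensional quantization, arXiv:2610.28547.

[2] D. Hug, Curvature relations and affine surface area for a general convex body and its polar, *Results Math.* 29 (1996), 233–248.

[3] K. Böröczky, Jr., Approximation of general smooth convex bodies, *Adv. Math.* 153 (2000), 325–341.

[4] K. J. Böröczky, F. Fodor, and D. Hug, The mean width of random polytopes circumscribed around a convex body, *J. London Math. Soc.* 81 (2010), 499–523.

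[5] E. M. Bronshtein and L. D. Ivanov, The approximation of convex sets by polyhedra, *Siberian Math. J.* 16 (1975), 852–853.

[6] R. M. Dudley, Metric entropy of some classes of sets with differentiable boundaries, *J. Approx. Theory* 10 (1974), 227–236.

[7] L. Fejes Tóth, *Lagerungen in der Ebene, auf der Kugel und im Raum*, Springer, 1953.

[8] I. Fonseca, S. Müller, and P. Pedregal, Analysis of concentration and oscillation effects generated by gradients, *SIAM J. Math. Anal.* 29 (1998), 736–756.

[9] S. Glasauer and P. M. Gruber, Asymptotic estimates for best and stepwise approximation of convex bodies III, *Forum Math.* 9 (1997), 383–404.

[10] S. Glasauer and R. Schneider, Asymptotic approximation of smooth convex bodies by polytopes, *Forum Math.* 8 (1996), 363–377.

[11] P. M. Gruber, Asymptotic estimates for best and stepwise approximation of convex bodies I, *Forum Math.* 5 (1993), 281–297.

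[12] P. M. Gruber, Asymptotic estimates for best and stepwise approximation of convex bodies II, *Forum Math.* 5 (1993), 521–538.

[13] D. P. Hardin, E. B. Saff, and O. Vlasiuk, Asymptotics of $k$-nearest neighbor Riesz energies, arXiv:2201.00474.

[14] M. Ludwig, A characterization of affine length and asymptotic approximation of convex discs, *Abh. Math. Sem. Univ. Hamburg* 69 (1999), 75–88.

[15] M. Ludwig, Asymptotic approximation of smooth convex bodies by general polytopes, *Mathematika* 46 (1999), 103–125.

[16] D. E. McClure and R. A. Vitale, Polygonal approximation of plane convex bodies, *J. Math. Anal. Appl.* 51 (1975), 326–358.

[17] R. T. Rockafellar, Second-order convex analysis, *J. Nonlinear Convex Anal.* 1 (2000), 1–16.

[18] R. Schneider, Zur optimalen Approximation konvexer Hyperflächen durch Polyeder, *Math. Ann.* 256 (1981), 289–301.

[19] R. Schneider, *Convex Bodies: The Brunn–Minkowski Theory*, 2nd ed., Cambridge University Press, 2014.

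[20] C. Schütt, Random polytopes and affine surface area, *Math. Nachr.* 170 (1994), 227–249.

[21] C. Schütt and E. Werner, The convex floating body, *Math. Scand.* 66 (1990), 275–290.

[22] G. C. Shephard and R. J. Webster, Metrics for sets of convex bodies, *Mathematika* 12 (1965), 73–88.
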